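\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{plain}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Fr}{\mathsf F}
\newcommand{\Av}{\mathcal A}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}

\title[Fredholm representations and the strong Novikov conjecture]
{On Fredholm Representations and the Problem of Mishchenko and Kasparov}
\author{Claude}
\date{Autonomous unpublished manuscript}

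\begin{document}
\begin{abstract}
A Fredholm representation of a discrete group $\Gamma$ is a unitary
representation together with a Fredholm operator that commutes with it
modulo compact operators. It determines a class in the $K$-theory of
$B\Gamma$. The approach of Mishchenko and Kasparov to the Novikov
conjecture asks that, rationally, all classes arise in this way. This is
the $K$-homological form of the strong Novikov conjecture. We prove that
it is false. For every $n\ge2$ we construct a torsion-free finitely
presented group $\Gamma$ and a subgroup $\Z^n$ with the following
properties.
\begin{enumerate}
\item[(1)] Every complex line bundle over the torus $B\Z^n$ extends to
$B\Gamma$.
\item[(2)] The class of every Fredholm representation of $\Gamma$ is
trivial on this torus, apart from its rank.
\end{enumerate}
Consequently, $K_0$ of the maximal group $C^*$-algebra of $\Gamma$
contains Bott classes of infinite order which pair to zero with all of
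its $K$-homology. The proof uses an operator-valued version of the
averaging argument by which $c_0$ fails Property~(H).
\end{abstract}

\maketitle

\section{Introduction and main results}

Kasparov and Yu \cite{KY} proved the strong Novikov conjecture for groups
that embed coarsely into a Banach space with Property~$(H)$. Had $c_0$
possessed this property, a single Bott element would have served for all
groups. Cheng, Cheng and Wang \cite{CCW} showed that it does not, by
averaging the translates of a sphere map and applying a Poincar\'e
inequality. Braga, Gartland, Lancien, Motakis, Perneck\'a and Schlumprecht
\cite{BGLMPS} showed that every Banach space which coarsely contains
expanders fails Property~$(H)$.

These theorems exclude one construction. They leave open whether each
group carries enough Fredholm operators of its own, obtained by any means.
We show that it need not.

\subsection{The Mishchenko--Kasparov problem}
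All groups are countable and discrete, and all Hilbert spaces are complex
and separable. If $\pi$ is a unitary representation on $H$ and $T$ is an
operator on $H$, we write $g(T)=\pi(g)T\pi(g)^*$.

\begin{definition}[\cite{Mishchenko,Kasparov}]
A \emph{Fredholm representation} of $\Gamma$ is a unitary representation
$\pi$ on a Hilbert space $H$, together with a self-adjoint operator $F$ of
norm at most one, such that $1-F^2$ and $g(F)-F$, $g\in\Gamma$, are
compact. It is \emph{even} if $H=H^+\oplus H^-$ is graded, $\pi$ preserves
the grading and $F$ reverses it. If no grading is given, it is \emph{odd}.
\end{definition}

In the even case $\ind F$ denotes the index of $F:H^+\to H^-$. In the odd
case we put $\ind F=0$. Let $C^*(\Gamma)$ be the maximal group
$C^*$-algebra. The homotopy classes of Fredholm representations form its
$K$-homology groups. A Fredholm representation gives a family of Fredholm
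operators over $B\Gamma$, whose index defines a homomorphism
\[
 \alpha:K^j(C^*(\Gamma))\longrightarrow RK^j(B\Gamma),\qquad j=0,1,
\]
into representable $K$-theory. We recall the construction in
Section~\ref{sec:index}.

Mishchenko \cite{Mishchenko} proved that the higher signatures given by
the image of $\alpha$ are homotopy invariant, and that this image is
rationally everything for closed manifolds of nonpositive curvature.
Kasparov \cite{Conspectus,Kasparov} formulated the strong Novikov
conjecture in two dual ways. One concerns the size of the image of
$\alpha$. The other asserts the rational injectivity of the assembly map
$K_*(B\Gamma)\to K_*(C^*(\Gamma))$. We state the first in its weakest
form. It compares $\alpha$ only with classes that exist on $B\Gamma$, so
neither torsion in $\Gamma$ nor divisibility in its homology can cause a
trivial failure.

\begin{problem}[Mishchenko and Kasparov]\label{prob:MK}
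Let $\Gamma$ be torsion-free, let $\xi\in RK^j(B\Gamma)$, and let
$Z\subset B\Gamma$ be a finite subcomplex. Is some nonzero multiple of
$\xi|_Z$ the restriction of a class in the image of $\alpha$?
\end{problem}

If a torsion-free group has a $\gamma$-element, then $\alpha$ is
surjective; see \cite{Kasparov} and \cite[Section~8]{MN}. Thus the answer
is positive for discrete subgroups of connected Lie groups
\cite{Kasparov}, for hyperbolic groups \cite{KS}, and for groups that
embed coarsely into Hilbert space \cite{Tu}. In general it is negative,
already for a line bundle over a two-dimensional torus. Write
$T^n=\R^n/\Z^n$.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there are a torsion-free finitely presented group
$\Gamma$ and a subgroup $\Z^n\le\Gamma$ for which the induced map
$\iota:T^n\to B\Gamma$ has the following properties.
\begin{enumerate}
\item Every complex line bundle over $T^n$ is the pullback of a line
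bundle over $B\Gamma$.
\item For every Fredholm representation $F$ of $\Gamma$, the class
$\iota^*\alpha(F)$ equals $\ind F\cdot1$ if $F$ is even, and is zero if
$F$ is odd.
\end{enumerate}
In particular, Problem~\ref{prob:MK} has a negative answer, and $\alpha$
is not rationally surjective.
\end{theorem}

Thus $RK^0(B\Gamma)$ maps onto $K^0(T^n)\cong\Z^{2^{n-1}}$, while the
Fredholm representations reach only a subgroup of rank one. Degree two is
the lowest in which this can happen, since integral classes of degree one
are pulled back from the group $\Z$.

\subsection{$K$-theory and $K$-homology of the group algebra}
On the same torus, the two forms of the strong Novikov conjecture give
opposite answers.

\begin{theorem}\label{thm:dual}
Let $\Gamma$ be the group of Theorem~\ref{thm:main}.
\begin{enumerate}
\item The map $K_0(C^*(\Z^n))\to K_0(C^*(\Gamma))$ is injective. However,
every element of $K^0(C^*(\Gamma))$ pairs with its image in the same way
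as a multiple of the trivial representation.
\item If $n=4$, there is a closed oriented $4$-manifold with fundamental
group $\Gamma$ which has a nonzero higher signature, although its
signature twisted by any even Fredholm representation is zero.
\item The group $\Gamma$ has no $\gamma$-element.
\end{enumerate}
\end{theorem}

Expanders have obstructed conjectures in this area since Gromov placed
them in groups \cite{Gromov}. Higson, Lafforgue and Skandalis \cite{HLS}
used them against the Baum--Connes conjecture with coefficients, and
Dranishnikov \cite{Dranishnikov} against the method of proper Lipschitz
cohomology. The closest recent results are three preprints of OpenAI. Two
of them disprove the rational injectivity of the reduced and the maximal
coarse assembly maps for unions of finite graphs \cite{OAI1,OAI2}. The
third disproves it for the reduced assembly map of a finitely generated
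torsion-free group \cite{OAI3}, and so already gives a group with no
$\gamma$-element. These statements do not decide Problem~\ref{prob:MK}.
Fredholm representations are modules over the maximal algebra, and the
class used in \cite{OAI3} has degree two, so it survives in that algebra
by \cite{HS}.

Our theorems do not contradict the Novikov conjecture, and we do not
settle the rational injectivity of the maximal assembly map. We also leave
open whether $\Gamma$ can be chosen with a finite classifying space.

\subsection{Outline of the proofs}
Let $F$ be a Fredholm representation, and average $g(F)$ over an expander
in the group. The average is a compact perturbation of $F$, so it has the
same index class. By the Poincar\'e inequality, its failure to be an
involution is bounded by the average of one fixed compact operator. If
left translation by each generator of $\Z^n$ carries the expander to
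within bounded distance of itself, the same bound controls the failure of
$\Z^n$-invariance. When the expanders carry random labels, the average of
a compact operator tends to zero off the invariant vectors. We are left
with an almost invariant invertible operator, whose class on the torus
vanishes.

Section~\ref{sec:principle} proves this obstruction principle.
Section~\ref{sec:labels} constructs the labelled expanders from Osajda's
small cancellation labellings. In Section~\ref{sec:group} we lift them to
an abelian extension of the resulting group, in which they are moved a
bounded distance by $\Z^n$, and we extend the line bundles of the torus.
The extension is a wreath-like product in the sense of Chifan, Ioana, Osin
and Sun \cite{CIOS}. Section~\ref{sec:finite} passes to a finite
presentation by a central version of Higman's rope trick and proves both
theorems.

\section{A Poincar\'e obstruction principle for Fredholm operators}
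\label{sec:principle}

This section shows that certain finite subsets of a group force all its
Fredholm representations to be trivial on a torus. The groups themselves
are constructed later.

\subsection{Index classes}\label{sec:index}
Let $Z$ be a finite complex with a map to $B\Gamma$, and let
$\widetilde Z$ be the induced $\Gamma$-cover. Choose a compactly supported
continuous function $\chi\ge0$ on $\widetilde Z$ with
$\sum_g\chi(g^{-1}z)=1$. For a Fredholm representation $(H,\pi,F)$, put
\[
 F_z=\sum_{g\in\Gamma}\chi(g^{-1}z)\,g(F),\qquad z\in\widetilde Z.
\]
Then $F_z-F$ is compact and $F_{gz}=g(F_z)$. Hence $(F_z)$ is a continuous
family of Fredholm operators on the flat bundle
$\widetilde Z\times_\Gamma H$. Its index $\alpha_Z(F)\in K^j(Z)$ is the
pullback of $\alpha(F)$.

We use the following standard properties. The class $\alpha_Z(F)$ is
additive, is compatible with restriction to subgroups, and is unchanged by
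compact perturbations of $F$. It vanishes if every $F_z$ is invertible. If
$\pi$ is trivial, it equals $\ind F\cdot1$, which we read as zero in the
odd case.

\begin{lemma}\label{lem:symmetry}
Let $F$ be a Fredholm representation of $\Z^n$, with standard generators
$e_1,\dots,e_n$. If $F^2=1$ and $\sum_i\|e_i(F)-F\|<1$, then
$\alpha_{T^n}(F)=0$.
\end{lemma}

\begin{proof}
Take $\chi(z)=\prod_i\max\{1-|z_i|,0\}$. If $z\in g_0+[0,1]^n$ with
$g_0\in\Z^n$, then $F_z$ is a convex combination of the operators $g(F)$,
$g\in g_0+\{0,1\}^n$. Each of them is at distance less than one from the
unitary $g_0(F)$. Hence $F_z$ is invertible.
\end{proof}

\subsection{Averaged operators}
Let $\Lambda$ be a group, and let $e_1,\dots,e_n$ be a basis of a subgroup
$G\cong\Z^n$. Put $e_{n+1}=e_{n+2}=1$. We write $\E_x$ for the uniform
average over a finite set.

\begin{definition}
An \emph{averaging sequence} for $(\Lambda,G)$ consists of finite sets
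$X_k$, permutations $x\mapsto x\sigma_i$ of $X_k$ for $1\le i\le n+2$, and
maps $\phi_k:X_k\to\Lambda$, with the following properties.
\begin{enumerate}
\item[(A1)] There is a finite set $\Sigma\subset\Lambda$ such that
$e_i\phi_k(x\sigma_i)\in\phi_k(x)\Sigma$ for all $k$, $x$ and $i$.
\item[(A2)] There is $\kappa>0$ such that every map $f$ from any $X_k$ to
a Hilbert space satisfies
\[
 \E_x\|f(x)\|^2-\|\E_xf(x)\|^2
 \le\kappa\sum_{i=n+1}^{n+2}\E_x\|f(x\sigma_i)-f(x)\|^2.
\]
\item[(A3)] If $\rho$ is a unitary representation of $\Lambda$ with no
nonzero invariant vector, then $\|\E_x\rho(\phi_k(x))\xi\|\to0$ for every
vector $\xi$.
\end{enumerate}
\end{definition}

Fix an averaging sequence and a Fredholm representation $(H,\pi,F)$ of
$\Lambda$. Define
\[
 \Av_k(T)=\E_x\,\phi_k(x)(T),\qquad F_k=\Av_k(F),\qquad
 D=1-F^2+\sum_{b\in\Sigma}\bigl(b(F)-F\bigr)^2.
\]
Then $F_k$ is a self-adjoint contraction, $F_k-F$ is compact, and $D$ is
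positive and compact. The point of the next lemma is that $D$ does not
depend on $k$.

\begin{lemma}\label{lem:operator}
For all $k$ and $1\le i\le n$,
\begin{equation}\label{eq:operator}
 \bigl(e_i(F_k)-F_k\bigr)^2\le\Av_k(D),\qquad
 0\le1-F_k^2\le(1+2\kappa)\Av_k(D).
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi=\phi_k$. By (A1), $e_i\phi(x\sigma_i)=\phi(x)b$ for some
$b\in\Sigma$ depending on $x$ and $i$. Thus the operator
\[
 R_{x,i}=\bigl(e_i\phi(x\sigma_i)\bigr)(F)-\phi(x)(F)
 =\phi(x)\bigl(b(F)-F\bigr)
\]
satisfies $R_{x,i}^2\le\phi(x)(D)$. For $\xi\in H$ and $1\le i\le n+2$, it
follows that
\begin{equation}\label{eq:edge}
 \E_x\|R_{x,i}\xi\|^2\le\langle\Av_k(D)\xi,\xi\rangle.
\end{equation}
Since $\sigma_i$ is a permutation, $e_i(F_k)-F_k=\E_xR_{x,i}$. The first
inequality now follows from \eqref{eq:edge} and convexity.

Next apply (A2) to $f(x)=\phi(x)(F)\xi$. For $i=n+1,n+2$, we have
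$f(x\sigma_i)-f(x)=R_{x,i}\xi$. Hence \eqref{eq:edge} gives
\[
 \Av_k(F^2)-F_k^2\le2\kappa\,\Av_k(D).
\]
Adding $\Av_k(1-F^2)\le\Av_k(D)$ proves the second inequality.
\end{proof}

\begin{theorem}\label{thm:obstruction}
Suppose that $(\Lambda,G)$ has an averaging sequence and that every
finite-dimensional unitary representation of $\Lambda$ is trivial. Then
every Fredholm representation $F$ of $\Lambda$ satisfies
$\alpha_{T^n}(F)=\ind F\cdot1$ on the torus $T^n=BG$.
\end{theorem}

\begin{proof}
Let $P$ be the projection onto the $\Lambda$-invariant vectors of $H$, and
put $Q=1-P$. We first show that
\begin{equation}\label{eq:decay}
 \varepsilon_k:=\|Q\Av_k(D)Q\|^{1/2}\longrightarrow0.
\end{equation}
The group $\Lambda$ acts unitarily by conjugation on the Hilbert--Schmidt
operators on $QH$. Suppose that $T\ne0$ is invariant. Then $T^*T$ has a
nonzero finite-dimensional invariant eigenspace in $QH$. By hypothesis
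$\Lambda$ acts trivially on it, contrary to the definition of $Q$. So (A3)
applies, and $\Av_k(T)\to0$ in norm for every Hilbert--Schmidt operator
$T$ on $QH$. The maps $\Av_k$ are contractions, so the same holds for
every compact operator on $QH$. Taking $T=QDQ$ proves \eqref{eq:decay}.

Let $R=e_i(F_k)-F_k$. By \eqref{eq:operator}, $\|RQ\|\le\varepsilon_k$.
Also $PRP=0$, since $\pi(e_i)P=P$. As $R$ is self-adjoint and
$R=RQ+QRP$, we obtain
\begin{equation}\label{eq:invariant}
 \|e_i(F_k)-F_k\|\le2\varepsilon_k.
\end{equation}
The operator $E_k=(1-F_k^2)^{1/2}$ is compact, and
$\|QE_k\|\le\sqrt{1+2\kappa}\,\varepsilon_k$ by \eqref{eq:operator}.
Since $\pi(e_i)-1=(\pi(e_i)-1)Q$, we have
\begin{equation}\label{eq:defect}
 \|(\pi(e_i)-1)E_k\|\le2\sqrt{1+2\kappa}\,\varepsilon_k.
\end{equation}

Let $\Lambda$ act on $H\oplus H$ by $\pi$ on the first summand and
trivially on the second. In the even case, give the second summand the
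opposite grading. Put
\[
 \widetilde F_k=\begin{pmatrix}F_k&E_k\\E_k&-F_k\end{pmatrix}.
\]
This is a compact perturbation of $F\oplus(-F)$, and it reverses the
grading in the even case. Therefore
\[
 \alpha_{T^n}(\widetilde F_k)=\alpha_{T^n}(F)-\ind F\cdot1.
\]
Moreover $\widetilde F_k^2=1$, and
$\|e_i(\widetilde F_k)-\widetilde F_k\|\to0$ by \eqref{eq:invariant} and
\eqref{eq:defect}. Lemma~\ref{lem:symmetry} shows that the left side
vanishes for large $k$.
\end{proof}

\section{Expanders with equidistributed labels}\label{sec:labels}

We now construct the sets $X_k$ as labelled graphs. A first labelling
gives small cancellation. We then insert random letters, which preserve
small cancellation and give (A3).

\subsection{Small cancellation labellings}
In a \emph{labelled graph}, each edge is oriented and carries a letter
from a finite alphabet. The labelling is \emph{reduced} if no two edges
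with the same letter have the same initial vertex or the same terminal
vertex. Paths are taken without backtracking. A path $\gamma$ has a label
$\ell(\gamma)$ in the free group on the alphabet. A sequence of finite
graphs $Y_k$ with a reduced labelling satisfies $C'(\lambda)$ if, for each
$k$, every path in $Y_k$ of length at least $\lambda\girth Y_k$ is the
only path in $\bigsqcup_jY_j$ with its label.

Fix $\sigma_1,\dots,\sigma_{n+2}\in\SL_2(\Z)$ which freely generate a free
group, and write $\tau=\sigma_{n+1}$. For a prime $p$, consider the graph
with vertex set $\SL_2(\Z/p)$ and edges $x\to x\sigma_i$. By the theorem
of Bourgain and Gamburd \cite[Theorem~1]{BG}, the edges with
$i\in\{n+1,n+2\}$ alone form a family of connected expanders for all large
$p$. This gives (A2) for scalar functions, and hence for Hilbert-valued
functions by summing over coordinates. It also shows that the diameter is
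$O(\log p)$. The girth is at least $c\log p$ for some $c>0$, since a
nontrivial reduced word of length $l$ represents an integer matrix other
than the identity with entries of size $e^{O(l)}$.

Choose a recursive sequence of such graphs $X_k$ whose girths $g_k$
satisfy $g_1\ge48$ and $g_{k+1}\ge g_k+12$. Osajda's theorem
\cite[Theorem~1]{Osajda} applies to sequences of connected graphs with
bounded degree, bounded ratio of diameter to girth, and girths increasing
in this way. It provides a $C'(1/12)$ labelling by a finite alphabet $A$.
The labelling can be taken recursive: in \cite[Section~2]{Osajda} the
graphs are labelled one after another, and each step can be carried out by
finite search. By replacing each letter with two letters if necessary, we
may assume that the edges are oriented from $x$ to $x\sigma_i$.

\subsection{Insertion of random letters}
Let $S=A\sqcup\{\sharp\}$, let $\Fr$ be the free group on $S$, and put
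$S_0=S\sqcup\{1\}$, where $1$ is the empty word. For $x\in X_k$, let
$a(x)\in A$ be the letter of the edge $x\to x\tau$. Given a function
$s:X_k\to S_0$, we replace this letter by the word
\[
 W(x)=a(x)\,\sharp\,s(x)\,a(x).
\]
On all other edges, we replace the letter $a$ by $a\,\sharp\,a$.
Subdividing each edge according to its word gives a graph $Y_k$ labelled
by $S$. We identify paths in $X_k$ with the corresponding paths in $Y_k$,
and from now on $\ell$ denotes the new label.

\begin{lemma}\label{lem:cancellation}
For any choice of the functions $s$, the sequence $(Y_k)$ satisfies
$C'(1/6)$.
\end{lemma}

\begin{proof}
Each edge word is positive, and it begins and ends with the old letter.
Hence the new labelling is reduced. Call the first two letters of an edge
word its \emph{marker}. In the label of a path, the subwords
$(a\,\sharp)^{\pm1}$ with $a\in A$ occur exactly where the path crosses a
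marker. The edges whose markers are crossed form a path in $X_k$, and its
old label can be read from these subwords.

Let $\gamma$ be a path in $Y_k$ of length at least
$\frac16\girth Y_k\ge g_k/2$. If it crosses $j$ markers, its length is at
most $4(j+2)$. Thus $j\ge g_k/8-2\ge g_k/12$. By the old $C'(1/12)$
condition, any path with the same label crosses the same markers at the
same times. Since the labelling is reduced, that path equals $\gamma$.
\end{proof}

For $\mathbf a\in A^l$, let $P_k(\mathbf a)$ be the proportion of
$x\in X_k$ with $(a(x\tau^j))_{0\le j<l}=\mathbf a$. For
$\mathbf s\in S_0^l$, let $P_k(\mathbf a,\mathbf s)$ be the proportion for
which, in addition, $(s(x\tau^j))_{0\le j<l}=\mathbf s$. A
\emph{$\tau$-cycle} is a simple cycle consisting of edges $x\to x\tau$.

\begin{lemma}\label{lem:random}
After passing to a recursive subsequence of $(X_k)$, we can choose the
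functions $s$ recursively so that the following hold for each $k$.
\begin{enumerate}
\item $\bigl|P_k(\mathbf a,\mathbf s)-|S_0|^{-l}P_k(\mathbf a)\bigr|<1/k$
for all $l\le k$, $\mathbf a\in A^l$ and $\mathbf s\in S_0^l$.
\item No nontrivial homomorphism $h:\Fr\to\Sym(k)$ kills the labels of all
$\tau$-cycles of $X_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k$. Let $X$ be a graph of the original sequence with girth greater
than $k$, and choose the values $s(x)$ independently and uniformly. The
proportion $P(\mathbf a,\mathbf s)$ has mean $|S_0|^{-l}P(\mathbf a)$. It
is the average of $|X|$ indicator variables, each independent of all but
at most $2k$ of them. Its variance is therefore at most $2k/|X|$. By
Chebyshev's inequality, (1) holds with probability tending to one as
$|X|\to\infty$.

Now fix a nontrivial $h$, and choose $s_0\in S$ with $h(s_0)\ne1$.
Condition on all but one of the inserted letters on a $\tau$-cycle. The
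values $1$ and $s_0$ of the remaining letter give different images under
$h$. So $h$ kills this cycle with probability at most $1-1/|S_0|$.
Distinct $\tau$-cycles are disjoint. Their number tends to infinity,
because an element of $\SL_2(\Z/p)$ has order at most $2p$. There are only
finitely many $h$, so (2) also holds with probability tending to one.

Both conditions are decidable. We can therefore search for the next graph
of the subsequence together with its function $s$.
\end{proof}

We fix these choices for the rest of the paper.

\subsection{A mean ergodic estimate}
The next lemma is a form of the random ergodic theorem in which the random
letters are interlaced with arbitrary ones.

\begin{lemma}\label{lem:ergodic}
Let $\Lambda$ be a quotient of $\Fr$. Suppose that the maps
$\phi_k:X_k\to\Lambda$ satisfy $\phi_k(x\tau)=\phi_k(x)W(x)$ for all $k$
and $x$. Then \textup{(A3)} holds, and every finite-dimensional unitary
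representation of $\Lambda$ is trivial.
\end{lemma}

\begin{proof}
The hypothesis shows that the label of every $\tau$-cycle is trivial in
$\Lambda$. By Lemma~\ref{lem:random}(2), $\Lambda$ has no nontrivial
finite quotient. Finitely generated linear groups are residually finite by
Malcev's theorem, so the last assertion follows.

Let $\rho$ have no nonzero invariant vector, and let $\|\xi\|=1$. Put
\[
 M=\frac1{|S_0|}\sum_{s\in S_0}\rho(s),\qquad
 M_a=\rho(a\,\sharp)\,M\,\rho(a)\quad(a\in A).
\]
If $\|M\eta\|=\|\eta\|$, then all the vectors $\rho(s)\eta$, $s\in S_0$,
are equal. Since $1\in S_0$ and $S$ generates $\Lambda$, this forces
$\eta=0$. Hence $J=(1-M^*M)^{1/2}$ has dense range.

Fix $\varepsilon>0$. Choose $K$ and vectors $\eta_a$ of norm at most $K$
with $\|M^*\rho(a\,\sharp)^{-1}\xi-J\eta_a\|\le\varepsilon$ for all
$a\in A$. For $\|\zeta\|\le1$, we then have
\begin{equation}\label{eq:step}
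 |\langle M_a\zeta,\xi\rangle|
 \le\varepsilon+K\|J\rho(a)\zeta\|
 =\varepsilon+K\bigl(\|\zeta\|^2-\|M_a\zeta\|^2\bigr)^{1/2}.
\end{equation}
For $y\in X_k$, define $\xi_0(y)=\xi$ and
$\xi_l(y)=M_{a(y\tau^{-l})}\xi_{l-1}(y)$. Sum \eqref{eq:step} along this
sequence and use the Cauchy--Schwarz inequality. The squared norms
telescope, so for every integer $R\ge2$,
\begin{equation}\label{eq:sum}
 \sum_{l=1}^{R-1}|\langle\xi_l(y),\xi\rangle|\le R\varepsilon+K\sqrt R.
\end{equation}

Let $m_k=\E_x\rho(\phi_k(x))\xi$. Since $\tau$ is a permutation, convexity
gives
\[
 \|m_k\|^2
 \le\E_x\Bigl\|\frac1R\sum_{j=0}^{R-1}\rho(\phi_k(x\tau^j))\xi\Bigr\|^2
 \le\frac1R+\frac2R\sum_{l=1}^{R-1}|c_{k,l}|,
\]
where
\[
 c_{k,l}=\E_x\bigl\langle
 \rho\bigl(W(x)W(x\tau)\cdots W(x\tau^{l-1})\bigr)\xi,\xi\bigr\rangle.
\]
For fixed $l$, Lemma~\ref{lem:random}(1) allows us to replace each
inserted letter by its average $M$, with an error tending to zero as
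$k\to\infty$. Writing $y=x\tau^l$, we obtain
$c_{k,l}=\E_y\langle\xi_l(y),\xi\rangle+o(1)$. By \eqref{eq:sum},
\[
 \limsup_{k\to\infty}\|m_k\|^2
 \le\frac1R+2\varepsilon+\frac{2K}{\sqrt R}.
\]
Let $R\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\section{A torus that moves the expanders a bounded distance}
\label{sec:group}

It remains to arrange (A1) without losing the cohomology of the torus. We
do this by making the cycles of $X_k$ represent elements of $\Z^n$, rather
than the identity.

\subsection{The group $\Lambda$}
Take the identity matrix as the base vertex of each $X_k$. Choose
recursively a free basis of each $\pi_1(X_k)$, and let $\mathcal B$ be the
union of these bases. Let $N$ be the normal closure in $\Fr$ of the words
$\ell(\gamma)$, $\gamma\in\mathcal B$, and put $\Delta=\Fr/N$.

A graphical $C'(1/6)$ presentation whose relators are read on free bases
of the fundamental groups is aspherical \cite[Theorem~2.18]{Gruber}. By
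Lemma~\ref{lem:cancellation}, this applies to $\Delta$. Thus $\Delta$ is
torsion-free of cohomological dimension at most two, and
\begin{equation}\label{eq:module}
 N/[N,N]\ \text{is the free $\Z\Delta$-module on }
 \{\ell(\gamma):\gamma\in\mathcal B\}.
\end{equation}

For a based loop $\gamma$ in $X_k$, let $c(\gamma)\in\Z^n$ be the vector
whose $i$-th coordinate is the signed number of $\sigma_i$-edges of
$\gamma$. Call the edges with $i>n$ \emph{untwisted}. They form a
connected spanning subgraph, so $c$ maps $\pi_1(X_k)$ onto $\Z^n$.

Let $V=\Z\Delta\otimes\Z^n$. By \eqref{eq:module}, there is a surjective
$\Fr$-equivariant homomorphism $\theta:N\to V$ with
$\theta(\ell(\gamma))=1\otimes c(\gamma)$ for all based loops $\gamma$.
Define $\Lambda=\Fr/\ker\theta$. We have an extension
\begin{equation}\label{eq:extension}
 1\longrightarrow V\longrightarrow\Lambda\longrightarrow\Delta
 \longrightarrow1,
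\end{equation}
so $\Lambda$ is torsion-free. Let $G=1\otimes\Z^n\subset V$, with its
standard basis $e_1,\dots,e_n$. For every based loop $\gamma$,
\begin{equation}\label{eq:loop}
 \ell(\gamma)=c(\gamma)\in G\quad\text{in }\Lambda.
\end{equation}

\begin{lemma}\label{lem:sequence}
The pair $(\Lambda,G)$ satisfies the hypotheses of
Theorem~\ref{thm:obstruction}.
\end{lemma}

\begin{proof}
Let $\phi_k(x)\in\Lambda$ be the label of a path of untwisted edges from
the base vertex to $x$. By \eqref{eq:loop}, it does not depend on the
path. Suppose that the edge $x\to x\sigma_i$ carries the word $b$. Close
this edge to a based loop with two untwisted paths. Then \eqref{eq:loop}
gives $\phi_k(x)\,b\,\phi_k(x\sigma_i)^{-1}=e_i$, that is,
\[
 e_i\,\phi_k(x\sigma_i)=\phi_k(x)\,b.
\]
All edge words have length at most four, so (A1) holds. We obtained (A2)
in Section~\ref{sec:labels}. For $i=n+1$ the last identity reads
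$\phi_k(x\tau)=\phi_k(x)W(x)$, and Lemma~\ref{lem:ergodic} gives the
remaining hypotheses.
\end{proof}

\subsection{Extending the line bundles}
Put $C=\bigwedge^2\Z^n$. We need a central extension of $\Lambda$ by $C$
with a recursive presentation.

\begin{lemma}\label{lem:central}
There is a central extension $1\to C\to\widetilde\Lambda\to\Lambda\to1$
such that $\widetilde\Lambda$ is finitely generated and recursively
presented, and lifts of the $e_i$ satisfy $[e_i,e_j]=e_i\wedge e_j$.
\end{lemma}

\begin{proof}
Consider the homology spectral sequence of \eqref{eq:extension}. We have
$H_2(\Delta;V)=0$ because $V$ is free, and $H_3(\Delta;\Z)=0$ by
asphericity. Hence
\begin{equation}\label{eq:injective}
 \bigl(\textstyle\bigwedge^2V\bigr)_\Delta\longrightarrow H_2(\Lambda;\Z)
 \quad\text{is injective}.
\end{equation}

Let $\Phi$ be the free group on $S\sqcup\{e_1,\dots,e_n\}$, and let $R$ be
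the kernel of $\Phi\to\Lambda$. For $\gamma\in\mathcal B$, write
$w_\gamma=e_1^{c_1(\gamma)}\cdots e_n^{c_n(\gamma)}$. We claim that $R$ is
normally generated by the words
\[
 r_\gamma=\ell(\gamma)w_\gamma^{-1}\quad(\gamma\in\mathcal B),\qquad
 r_{i,j,f}=[e_i,fe_jf^{-1}]\quad(1\le i,j\le n,\ f\in\Fr).
\]
Indeed, in the group with these relators, the normal closure of the $e_i$
is abelian and the quotient by it is $\Delta$. This normal closure is a
$\Z\Delta$-module generated by the $e_i$. It maps onto the free module
$V$, sending these generators to a basis, and hence is isomorphic to $V$.
This proves the claim.

Next we show that the assignment
\[
 r_\gamma\longmapsto0,\qquad r_{i,j,f}\longmapsto e_i\wedge e_j
\]
defines a homomorphism $u:R/[\Phi,R]\to C$. Suppose that an integer
combination of the relators vanishes in $R/[\Phi,R]$. Setting all $e_i=1$
maps this group to $N/[\Fr,N]$. The $r_{i,j,f}$ go to zero, and the
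$r_\gamma$ go to a basis by \eqref{eq:module}. So the coefficients of all
$r_\gamma$ vanish.

In Hopf's formula $H_2(\Lambda;\Z)=(R\cap[\Phi,\Phi])/[\Phi,R]$, the word
$r_{i,j,f}$ represents the image of $e_i\wedge fe_j\in\bigwedge^2V$. By
\eqref{eq:injective}, the corresponding combination of these elements
vanishes in $(\bigwedge^2V)_\Delta$. Apply the augmentation $V\to\Z^n$.
The same combination of the elements $e_i\wedge e_j$ then vanishes in $C$,
as required.

Let $\widetilde\Lambda$ be the pushout along $u$ of the central extension
$\Phi/[\Phi,R]$ of $\Lambda$. It is generated by $S$, the $e_i$ and a
basis of $C$. Its defining relations say that $C$ is central, that
$r_\gamma=1$, and that $r_{i,j,f}=e_i\wedge e_j$. This presentation is
recursive.
\end{proof}

\section{Finite presentation and proofs of the main theorems}
\label{sec:finite}

\subsection{A central rope trick}
Higman's theorem \cite{Higman} embeds every finitely generated recursively
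presented group in a finitely presented group. If the first group is
torsion-free, the second can be taken torsion-free
\cite[Theorem~2.2]{Chiodo}. An arbitrary such embedding may kill
second homology. The following variant of Higman's rope trick
\cite[Section~IV.7]{LS} keeps the classes we need.

\begin{lemma}\label{lem:rope}
The group $\Lambda$ embeds in a torsion-free finitely presented group
$\Gamma$ in such a way that $\widetilde\Lambda$ is the restriction of a
central extension of $\Gamma$ by $C$.
\end{lemma}

\begin{proof}
Write $\widetilde\Lambda=\Psi/R$, where $\Psi$ is free of finite rank and
$R$ is recursively enumerable. Let $\Psi'$ be a second copy of $\Psi$, and
form the double $L=\Psi*_R\Psi'$. It is finitely generated, recursively
presented and torsion-free. Embed it in a torsion-free finitely presented
group $U$. Let $\psi:L\to\widetilde\Lambda$ be the quotient map on $\Psi$
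and the trivial map on $\Psi'$.

Since $C$ is central, $(l,z)\mapsto(l,\psi(l)z)$ is an injective
homomorphism $L\times C\to U\times\widetilde\Lambda$. Form the HNN
extension
\[
 \widetilde\Gamma=\bigl\langle U\times\widetilde\Lambda,\ t\ \big|\
 t^{-1}(l,z)t=(l,\psi(l)z),\ l\in L,\ z\in C\bigr\rangle.
\]
Keep only the finitely many relations of $U$, the commutation relations
between generators of the two factors, and the relations involving $t$ for
generators of $L$ and $C$. These imply the remaining relations. Indeed,
let $r\in R$, let $r'$ be its copy in $\Psi'$, and let $\bar r$ be the
same word in the generators of $\widetilde\Lambda$. The equality $r=r'$
holds in $U$. Conjugating it by $t$ gives $r\bar r=r'$, and hence
$\bar r=1$. Thus $\widetilde\Gamma$ is finitely presented.

The subgroup $C$ is central in $\widetilde\Gamma$ and finitely generated.
So $\Gamma=\widetilde\Gamma/C$ is finitely presented. It is an HNN
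extension of the torsion-free group $U\times\Lambda$, and hence is
torsion-free and contains $\Lambda$. The preimage of $\Lambda$ in
$\widetilde\Gamma$ is $\widetilde\Lambda$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Gamma$ from Lemma~\ref{lem:rope}, with the subgroup
$G\cong\Z^n$. The extension $\widetilde\Gamma$ defines a class in
$H^2(\Gamma;C)$. By Lemma~\ref{lem:central}, its restriction to $G$ is,
up to sign, the identity element of
\[
 H^2(G;C)=\operatorname{Hom}\bigl(\textstyle\bigwedge^2\Z^n,C\bigr).
\]
Composing with homomorphisms $C\to\Z$ shows that
$H^2(B\Gamma;\Z)\to H^2(T^n;\Z)$ is onto. Complex line bundles are
classified by these groups, which proves (1).

A Fredholm representation of $\Gamma$ restricts to one of $\Lambda$.
Hence (2) follows from Lemma~\ref{lem:sequence} and
Theorem~\ref{thm:obstruction}.

Finally, choose a line bundle $\mathcal L$ over $B\Gamma$ with
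$c_1(\iota^*\mathcal L)\ne0$, and a finite subcomplex $Z$ containing
$\iota(T^n)$. By (2), no nonzero multiple of $[\mathcal L]|_Z$ comes from a
Fredholm representation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Write $\mu$ for the assembly maps. The map
$\mu:K_0(T^n)\to K_0(C^*(\Z^n))$ is an isomorphism. Let
$0\ne h\in K_0(T^n)$. Its Chern character pairs nontrivially with a
product, possibly empty, of classes of degree two. These classes extend to
$B\Gamma$ by Theorem~\ref{thm:main}(1). Hanke and Schick \cite{HS} proved
that the maximal assembly map is nonzero on every class detected by the
subring of rational cohomology generated in degrees at most two. Thus
$\mu(\iota_*h)\ne0$.

On the other hand, $\alpha$ is dual to the assembly map
\cite[Section~6]{Kasparov}. For an even Fredholm representation $F$,
Theorem~\ref{thm:main}(2) gives
\[
 \langle F,\mu(\iota_*h)\rangle
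 =\langle\iota^*\alpha(F),h\rangle
 =\ind F\cdot\langle1,h\rangle.
\]
This is the pairing with $\ind F$ times the trivial representation, and
(1) follows.

Let $n=4$. Since $\Gamma$ is finitely presented, finitely many surgeries
turn $\iota:T^4\to B\Gamma$ into a bordant map $M\to B\Gamma$ which is an
isomorphism on fundamental groups. Higher signatures and twisted
signatures are bordism invariants, so we may compute them on $T^4$. By
Theorem~\ref{thm:main}(1), some product of two classes in
$H^2(B\Gamma;\Z)$ is nonzero on $T^4$, and gives a nonzero higher
signature. By Theorem~\ref{thm:main}(2), the signature twisted by $F$ is
$\ind F$ times the signature of $T^4$, which is zero. This proves (2).

If $\Gamma$ had a $\gamma$-element, then $\alpha$ would be surjective,
since $\Gamma$ is torsion-free. This contradicts Theorem~\ref{thm:main}
and proves (3).
\end{proof}

\end{document}
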